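\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\title{Physical measures of spatial discretizations of a prevalent smooth map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{ques}{Question}
\newtheorem{rem}[lemma]{Remark}

\newcounter{lesson}
\newenvironment{constat}{\par\bigskip\noindent\stepcounter{lesson}\sffamily\thelesson)}{\par\bigskip}

\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
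\newcommand{\PP}{\mathbf{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{abstract}
We study the long-term statistics of a smooth chaotic map that is iterated with a fixed number of digits, that is, rounded at each step to a grid of mesh $1/N$. For generic conservative homeomorphisms, these statistics are known to accumulate on all the invariant measures. We prove that the opposite holds for prevalent $C^r$ expanding maps of the torus $\T^d$, for every $d\ge1$ and $2\le r\le\infty$. Along a set of orders $N$ of density one, which contains the powers of $2$ and of $10$, all but $N^{o(1)}$ points of the grid fall into cycles that equidistribute to the SRB measure. Moreover, the iterates of the uniform measure follow those of Lebesgue measure, uniformly for all times. In the sense of prevalence and for these orders, this answers questions of Guih\'eneuf and Monge and of Lanford.

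The main step also holds near every hyperbolic attractor of a prevalent map, and for all large $N$: every computed orbit segment made of at least $\exp((\log N)^{1/3})$ distinct points is nearly equidistributed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A computer that is asked to iterate a map actually iterates a map of a finite set. If the system is chaotic, the computed orbit leaves the true one after a number of steps comparable to the number of digits. Later on it closes up into a cycle created by the roundoff. Time averages along such orbits are nevertheless the usual way of estimating the physical measure of a system. The aim of this paper is to justify this practice for typical expanding maps, and partly for typical hyperbolic attractors.

We use the model of \cite{Gui15}. Let $E_N=(\frac1N\Z)^d/\Z^d$ be the uniform grid of the torus $\T^d$, let $P_N:\T^d\to E_N$ be the projection on a nearest point, and let $\Leb_N$ be the uniform probability measure on $E_N$. The \emph{discretization} of $f:\T^d\to\T^d$ is the map $f_N=P_N\circ f:E_N\to E_N$. The orbit of $x\in E_N$ under $f_N$ falls into a cycle, and we denote by $\mu^f_{N,x}$ the uniform probability measure on this cycle. The physical measure of $f_N$ is
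\[\mu^f_N=\int\mu^f_{N,x}\,d\Leb_N(x)=\lim_{T\to\infty}\frac1T\sum_{j<T}(f_N^j)_*\Leb_N.\]
For $f(x)=2x$ and $N$ a power of $2$, this measure is the Dirac mass at $0$. So one can only hope for a statement about typical maps.

\begin{ques}
For a typical smooth chaotic map $f$, do the measures $\mu_N^f$ converge to the physical (SRB) measure of $f$?
\end{ques}

In low regularity the known results are negative. P.-A.~Guih\'eneuf proved in \cite{Gui15} that for a generic conservative homeomorphism, the measures $\mu^f_N$ accumulate on all the invariant measures. In \cite{Gui18} he obtained the same conclusion for the cycle reached from a generic point, when $f$ is a $C^1$-generic conservative diffeomorphism or expanding circle map.

There are two classical positive results. T.~Miernowski \cite{Mie} proved convergence for uniquely ergodic homeomorphisms. P.~G\'ora and A.~Boyarsky \cite{GB} proved that if $f$ has a unique absolutely continuous invariant measure, then orbit segments that fill a fixed proportion of the grid equidistribute to it. However, generic expanding circle maps have no such segments (see \cite{Gui19,GM1}).

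O.~E.~Lanford \cite{Lan} proposed smooth expanding circle maps as the test case for the problem. He asked whether the statistics of $f_N^j$ are correct in the range $\log N\ll j\ll\sqrt N$, where the cycles should not yet matter. The theorems of P.~Flockermann \cite{Flo}, I.~Vladimirov \cite{Vla}, Guih\'eneuf \cite{Gui19}, and Guih\'eneuf and M.~Monge \cite{GM1} describe $f_N^j$ when $j$ is fixed and $N$ goes to infinity. The question above is asked in \cite{GM1} for generic $C^r$ expanding circle maps with $r>1$, and the simulations of \cite{GM2} suggest a positive answer. For recent experiments on the bias caused by roundoff, see \cite{AC}. The theory of stochastic stability \cite{Kif} does not apply, because the roundoff error at a given point is the same at each visit.
\bigskip

In this paper ``typical'' means \emph{prevalent}, which is the analogue of ``almost every'' in infinite dimension \cite{Chr,HSY}. We define in section~\ref{secFrame} a random $C^\infty$ function $\xi$, and we prove that for \emph{every} $f_0\in C^r(\T^d,\T^d)$ the map $f=f_0+\xi$ almost surely has the stated properties. Here $d\ge1$, and $r\ge2$ is an integer or $\infty$. The map is drawn only once. It is the same for all $N$, and no noise is added during the iteration. We set
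\[\ell_N=\big\lceil\exp\big((\log N)^{1/3}\big)\big\rceil,\]
and we denote by $\dist$ a distance defining the weak-$*$ topology. The results can be summarized in three statements.

\begin{constat}
A computed orbit has the right statistics as long as it does not repeat itself.
\end{constat}

By an \emph{attractor} we mean a transitive uniformly hyperbolic attractor, or the whole torus when the map is expanding (definition~\ref{defAttr}).

\begin{theoA}
For a prevalent $f\in C^r(\T^d,\T^d)$ the following holds. Let $\Lambda$ be an attractor of $f$ with SRB measure $\mu_f$, let $K$ be a compact subset of its basin, and let $\eta>0$. For every large enough $N$, every $x\in E_N\cap K$ and every $T\ge\ell_N$ such that the points $x,f_N(x),\dots,f_N^{T-1}(x)$ are distinct,
\[\dist\Big(\frac1T\sum_{t<T}\delta_{f_N^t(x)}\,,\,\mu_f\Big)<\eta.\]
\end{theoA}

Thus the length of order $N^d$ required in \cite{GB} can be replaced by $N^{o(1)}$. There is no exceptional starting point, and the hypothesis can be checked during the computation. In particular, all the cycles of length at least $\ell_N$ equidistribute. Some condition on the length is needed: if $f$ has a fixed point $p$, then $P_N(p)$ is fixed by $f_N$ whenever $Np$ is close enough to $\Z^d$, and this happens for infinitely many $N$.

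\begin{constat}
The physical measure of a typical smooth expanding map can be read on the cycles of a single discretization.
\end{constat}

Fix any set $\NN_0$ of positive integers with $\sum_{N\in\NN_0}e^{-\sqrt{\log N}}<\infty$, for instance the set of all powers of $2$ and of $10$.

\begin{theoB}
For a prevalent $C^r$ expanding map $f$ of $\T^d$, there is a set $\NN\supset\NN_0$ of density one such that
\[\mu_N^f\longrightarrow\mu_f\qquad\text{as }N\to\infty,\ N\in\NN.\]
More precisely, for large $N\in\NN$, at most $\exp((\log N)^{5/6})$ points of $E_N$ fall into cycles of length less than $\ell_N$, and $\mu^f_{N,x}\to\mu_f$ uniformly over all the other points $x$.
\end{theoB}

\begin{constat}
No upper bound on the number of iterations is needed.
\end{constat}

\begin{theoC}
For a prevalent $C^r$ expanding map $f$ of $\T^d$, the set $\NN$ can be chosen so that, in addition,
\[\sup_{j\ge0}\ \dist\big((f_N^j)_*\Leb_N\,,\,f^j_*\Leb\big)\longrightarrow0\qquad\text{as }N\to\infty,\ N\in\NN.\]
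\end{theoC}

Hence $(f_N^j)_*\Leb_N\to\mu_f$ when $j$ and $N\in\NN$ go to infinity in any way. This covers Lanford's range, and shows that the restriction $j\ll\sqrt N$ can be dropped.
\bigskip

Let us say what we do not prove. We do not know whether theorems B and C hold for Baire generic maps, nor whether they extend to invertible attractors (see remark~\ref{remInv}). We also do not obtain convergence along the full sequence of orders. In low dimension we do not expect it. For a random map of a set with $N^d$ elements, a fixed point attracts half of the set with probability of order $N^{-d/2}$, and this is not summable when $d\le2$.

The dominant cycles of an expanding map are expected to have length about $N^{d/2}$. A smooth map has too few parameters at scale $1/N$ for that many roundoff errors to be independent. We therefore never follow an orbit for more than $N^{o(1)}$ steps. Going forwards, we show that a segment of length $\ell_N$ without repetition is badly distributed with such a small probability that no such segment exists in the whole grid. Going backwards, we show that the trees of preimages attached to the short cycles behave like critical branching processes, and die out.

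Several ingredients come from earlier work. Lemma~\ref{lemKick} compares a parameter with a point of the phase space, as is usual in parameter exclusion \cite{BC}. Perturbations along finite orbits are a standard tool for prevalence \cite{KaHu}. The last step of the proof of theorem A, from domination to convergence, is the argument of \cite{GB}. Random trees of preimages appear, for a fixed depth, in \cite{Flo,Vla,Gui19}. The monotonicity used for theorem C is the one behind the zero--two law \cite{OS}.
\bigskip

Section~\ref{secFrame} sets up the framework. Part~\ref{partA} proves theorem A, and part~\ref{partB} proves theorems B and C.

\section{Framework}\label{secFrame}

\subsection*{Notation}
We write $|x-y|$ for the distance on $\T^d$ and $|X|$ for the cardinality of a finite set. We take a sequence $(\varphi_i)_{i\ge1}$ that is dense among the $1$-Lipschitz functions $\T^d\to[0,1]$, and set $\dist(\mu,\nu)=\sum_i2^{-i}|\mu(\varphi_i)-\nu(\varphi_i)|$. An \emph{$\alpha$-pseudo-orbit} of $g$ is a sequence such that $|y_{t+1}-g(y_t)|\le\alpha$ for all $t$. Throughout the paper,
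\[L=\log N,\qquad \ell=\ell_N,\qquad F=f_N.\]

\subsection*{Prevalent properties}
For $k\ge1$, set
\[\delta_k=2^{-k},\qquad\eps_k=k^{-k}.\]
There are $2^k$ \emph{layers} of \emph{level} $k$. For $0\le i<2^k$, the $i$-th layer is the partition of $\T^d$ into half-open cubes of side $\delta_k$ with vertices in $i\delta_k^2(1,\dots,1)+\delta_k\Z^d$. These cubes are called \emph{windows}. The \emph{core} of a window is the set of its points at distance at least $\delta_k^2/3$ from its boundary. A real number is at distance less than $\delta_k^2/3$ from at most one multiple of $\delta_k^2$. So a point of $\T^d$ lies in a core of each layer of level $k$, with at most $d$ exceptions. Therefore
\begin{equation}\label{eqLayer}
\text{a set of fewer than $2^k/d$ points lies in the cores of some layer of level $k$.}
\end{equation}

For each window $w$ of level $k$, choose a smooth function $\psi_w:\T^d\to[0,1]$ supported in the interior of $w$. We ask that $\psi_w=1$ at the points of $w$ at distance at least $\delta_k^2/4$ from the boundary, and that $\|\psi_w\|_{C^s}\le C_s\delta_k^{-2s}$ for all $s$. Let the \emph{coefficients} $a_w$ be independent and uniform in $[-1,1]^d$, and set
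\[\xi_k=\eps_k\sum_{w\text{ of level }k}a_w\psi_w,\qquad\xi=\sum_{k\ge1}\xi_k.\]
Whatever the coefficients are, $\|\xi_k\|_{C^s}\le C'_s2^{(2s+1)k}\eps_k$. So $\xi$ takes its values in a compact subset of $C^\infty(\T^d,\R^d)$, and $\|\xi_k\|_{C^2}\le\sqrt{\eps_k}$ for large $k$.

\begin{definition}
A property holds for a \emph{prevalent} $f\in C^r(\T^d,\T^d)$ if, for every $f_0\in C^r(\T^d,\T^d)$, it holds almost surely for $f=f_0+\xi$. A property $(P)$ holds for a prevalent expanding map if ``$f$ is not expanding or satisfies $(P)$'' holds for a prevalent $f$.
\end{definition}

This implies prevalence in the sense of \cite{Chr,HSY} in the abelian group $C^r(\T^d,\T^d)$. In particular, such properties hold on dense sets.

\subsection*{Attractors}
\begin{definition}\label{defAttr}
A compact set $\Lambda$ is an \emph{attractor} of $f$ in either of the following cases.
\begin{itemize}
\item The map $f$ is expanding for some Riemannian metric, and $\Lambda=\T^d$.
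\item The map $f$ is a diffeomorphism from a neighbourhood of $\Lambda$ onto its image, $\Lambda$ is a transitive hyperbolic set with nontrivial unstable bundle, and $\Lambda=\bigcap_{t\ge0}f^t(U)$ for some open set $U$ with $f(\overline U)\subset U$.
\end{itemize}
\end{definition}

We denote by $u$ the dimension of the unstable bundle $E^u$. In the expanding case, $E^u=\R^d$ and $E^s=0$.

We now list the classical facts that we use (see \cite{Bow,KH,Via,Bal}). Given a $C^2$ map and one of its attractors, there are a neighbourhood $U$ of the attractor and a bounded $C^2$-neighbourhood $\U$ of the map such that, for $g\in\U$, the set $\Lambda_g=\bigcap_{t\ge0}g^t(U)$ is an attractor of $g$. We denote its SRB measure by $\mu_g$. For $z\in\Lambda_g$ we set
\begin{gather*}
J_n(z)=\big|\det Dg^n|_{E^u(z)}\big|,\\
B_n(z,b)=\{z'\in\Lambda_g:\ |g^tz-g^tz'|\le b\text{ for }0\le t\le n\}.
\end{gather*}
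A subset of $\Lambda_g$ is \emph{$(n,b)$-separated} if $z'\notin B_n(z,b)$ for any two distinct points $z,z'$ of it. One can choose $U$, $\U$ and constants $C,\lambda>1$ and $\kappa,\rho>0$ so that the following holds for every $g\in\U$ and every small enough $\alpha\ge0$. The constant $\rho$ is taken so small that $10\rho\|g\|_{C^2}\le\kappa$ and, in the expanding case, that $g$ is injective on balls of radius $10\rho$.

\begin{enumerate}[(H1)]
\item \emph{Shadowing.} An $\alpha$-pseudo-orbit $(y_t)_{t\ge0}$ that starts in $U$ stays in $U$, and there is $z\in\Lambda_g$ with $|y_t-g^tz|\le C(\alpha+\lambda^{-t})$. If the pseudo-orbit has period $p$, one can take $g^pz=z$ and $|y_t-g^tz|\le C\alpha$.
\item \emph{Expansivity.} If two $\alpha$-pseudo-orbits in $U$ are within distance $b\le10\rho$ at all times of $[t-j,t+j]$, then at time $t$ they are within $C(\alpha+b\lambda^{-j})$. In the expanding case the times of $[t,t+j]$ suffice.
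\item \emph{Gibbs property.} One has $J_n\ge\lambda^n/C$, and $J_n$ varies by a factor at most $C$ on $B_n(z,10\rho)$. For $\rho/10\le b\le10\rho$,
\[C^{-1}\le J_n(z)\,\mu_g(B_n(z,b))\le C.\]
\item \emph{Cones.} There are cones $\mathcal C(z)$, $z\in\Lambda_g$, uniformly transverse to $E^s(z)$, with $E^u(z')\subset\mathcal C(z)$ when $|z-z'|\le10\rho$, and with the following property. Let $A_0,\dots,A_{n-1}$ be matrices such that $e_t=\|A_t-Dg(g^tz)\|\le\kappa$. Then $A_{n-1}\cdots A_0$ maps $\mathcal C(z)$ into $\mathcal C(g^nz)$ and expands the vectors of $\mathcal C(z)$ by at least $\lambda^n/C$. Its Jacobian on any $u$-plane of $\mathcal C(z)$ is at least $C^{-1}e^{-C\sum e_t}J_n(z)$.
\item \emph{Statistical stability.} The measure $\mu_g$ is ergodic and depends continuously on $g$.
\item \emph{Transfer operator.} In the expanding case, let $\mathcal L\phi(y)=\sum_{gz=y}\phi(z)/J_1(z)$. The functions $\mathcal L^j1$ are uniformly bounded and uniformly Lipschitz. The density $h$ of $\mu_g$ satisfies $\mathcal Lh=h$, $C^{-1}\le h\le C$ and $\|\mathcal L^j1-h\|_\infty\le C\lambda^{-j}$.
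\end{enumerate}

The set $U$ can be taken to be a finite union of rational balls, and $C^2(\T^d,\T^d)$ is separable. So countably many pairs $(U,\U)$ account for all the attractors of all maps. If $f_0+\xi\in\U$, then there is $k_0$ such that $f_0+\xi$ stays in $\U$ when the coefficients of level at least $k_0$ are changed arbitrarily. This last property only involves the levels below $k_0$. We condition on these levels, and take a countable union over $(U,\U,k_0)$. This allows us to make the following assumption.

\emph{From now on $(U,\U)$ is fixed, the coefficients below some level are frozen, and $f\in\U$ for all values of the other coefficients.}

The letters $C$ and $c$ denote positive constants that depend only on $(U,\U)$ and may change from line to line. The integer $N$ is always large. For a given $N$ we use only two levels, $k=\lfloor L^{3/4}\rfloor$ and $k=\lfloor L^{19/20}\rfloor$, and we write $\delta=\delta_k$, $\eps=\eps_k$. In both cases $\eps$ is smaller than any fixed power of $\delta$, and $1/N$ is smaller than any fixed power of $\eps$. We set $L'=\lceil L/\log\lambda\rceil$, so that $\lambda^{-L'}\le1/N$.

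\subsection*{Two consequences of hyperbolicity}
\begin{lemma}\label{lemSmall}
For $g\in\U$, $y\in\T^d$, $j\ge1$ and $\alpha>0$,
\[\mu_g(B(y,\alpha))\le C\alpha^c\qquad\text{and}\qquad\mu_g\{z:|g^jz-z|\le\alpha\}\le C\alpha^c.\]
Moreover, $g^j$ has at most $C^j$ fixed points in $\Lambda_g$.
\end{lemma}

\begin{proof}[Proof of lemma \ref{lemSmall}]
We may suppose that $\alpha$ is small. Let $m=\lfloor c\log(1/\alpha)\rfloor$ with $c$ small. Then $\Lambda_g\cap B(y,\alpha)$ is contained in a set $B_m(z,\rho)$, and (H3) gives the first bound.

By (H2), the sets $B_j(p,\rho)$ associated to the fixed points $p$ of $g^j$ are disjoint. So $\sum_p1/J_j(p)\le C$, which gives the last assertion. By (H1), a point $z\in\Lambda_g$ with $|g^jz-z|\le\alpha$ belongs to some $B_{j+m}(p,\rho)$. These sets have total measure at most $C\lambda^{-m}\sum_p1/J_j(p)\le C\alpha^c$.
\end{proof}

\begin{lemma}[Itineraries]\label{lemItin}
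Let $V$ be a union of at most $W\ge2$ sets of diameter at most $2\delta^{1/8}$.
\begin{enumerate}[(a)]
\item For $g\in\U$, the $\sqrt\eps$-pseudo-orbits of $g$ contained in $V$, of a given length at most $3L'$, can be split into at most $W^{CL/k}$ classes such that two members of a class are $\rho$-close at all times.
\item At most $W^{CL/k}$ points $x_0\in E_N$ belong to a segment $(x_t)_{|t|\le L'}$ of an $F$-orbit contained in $U\cap V$. In the expanding case, the same holds for segments $(x_t)_{0\le t\le L'}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of lemma \ref{lemItin}]
Two $\sqrt\eps$-pseudo-orbits that are $2\delta^{1/8}$-close at some time remain $\rho$-close during the next $m=\lfloor ck\rfloor$ steps. So it suffices to record, once every $m$ steps, one of the $W$ sets that contains the current point. This proves (a). Orbits of $F$ are $C/N$-pseudo-orbits of $f$. By (H2), the points $x_0$ coming from a given class lie in a ball of radius $C/N$, and such a ball contains at most $C$ points of $E_N$.
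\end{proof}

\part{Discretizations near a hyperbolic attractor}\label{partA}

In this part,
\[k=\lfloor L^{3/4}\rfloor,\qquad n=\lfloor L^{4/5}\rfloor.\]
During $n$ steps a perturbation of size $\eps$ becomes macroscopic, while roundoff errors remain negligible. Indeed, $\log(1/\eps)=o(n)$ and $n=o(L)$.

\section{The effect of one coefficient}\label{secKick}

Fix a layer of level $k$, and condition on all the coefficients outside this layer. Let $g_0$ be the map obtained from $f$ by setting the coefficients of the layer to zero. In this part, ``window'' means a window of this layer.

Fix a large constant $T_0$, depending only on the constants of (H1)--(H4). A window $w$ is \emph{sticky} if some $\delta$-pseudo-orbit of $g_0$ starting in $w\cap U$ comes back to $w$ within $T_0$ steps. By (H1), such a window is $C\delta$-close to a periodic point of period at most $T_0$. By lemma~\ref{lemSmall}, the number of sticky windows is bounded by a constant.

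The next lemma says that a single coefficient suffices to make the future of an orbit typical. The orbit is allowed to visit windows whose coefficients are already known, and even to come back to its initial window.

\begin{lemma}\label{lemKick}
Let $w$ be a window that is not sticky. Fix all the coefficients except $a=a_w$, and write $f=f_a=g+\eps a\psi_w$. Let $x\in E_N$ be in the core of $w$, and suppose that $x$ is the endpoint of an $\eps$-pseudo-orbit of $g$ that starts in $U$ and has at least $L$ steps. For a Borel set $S\subset(\T^d)^{3n+1}$, let $S^b$ be the set of $z\in\Lambda_g$ such that $(z,gz,\dots,g^{3n}z)$ is at distance less than $b$ from $S$, for the sup metric. Then
\[\PP_a\big((F^nx,\dots,F^{4n}x)\in S\big)\le C\mu_g(S^\delta).\]
\end{lemma}

\begin{proof}[Proof of lemma \ref{lemKick}]
Set $T=5n$ and $y_t(a)=f_a^t(x)$, so that $y_1(a)=g(x)+\eps a$. For $t\le T$ we have $|F^tx-y_t(a)|\le C^t/N\le\eps$. By (H1) and the hypothesis on $x$, there is $z(a)\in\Lambda_g$ such that $|y_t(a)-g^tz(a)|\le C_1\eps$ for all $t\ge0$, with $C_1$ a constant.

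\smallskip\noindent\emph{Step 1: following a given orbit.} Let $z\in\Lambda_g$, and let $\mathcal A$ be the set of $a$ such that $|y_t(a)-g^tz|\le2\rho$ for all $t\le T$. We claim that
\begin{equation}\label{eqBowen}
\PP_a(\mathcal A)\le C\eps^{-u}/J_T(z).
\end{equation}
By Fubini's theorem, it suffices to bound the $u$-volume of $\mathcal A$ in an affine slice parallel to $E^u(gz)$.

Let $a\ne a'$ be two points of $\mathcal A$ in such a slice, and set $\Delta_t=y_t(a)-y_t(a')$. Then $\Delta_1=\eps(a-a')\in\mathcal C(gz)$, and
\[\Delta_{t+1}=A_t\Delta_t+\psi_w(y_t(a'))\Delta_1,\qquad\|A_t-Dg(g^tz)\|\le\kappa/2,\]
where $A_t$ is an average of $Df_a$. As $w$ is not sticky, the last term vanishes for $1\le t\le T_0$. We check by induction that it can be written $A'_t\Delta_t$ with $\|A'_t\|\le\min(C\lambda^{-t},\kappa/2)$. Indeed, if this holds before time $t$, then (H4) gives $|\Delta_t|\ge\lambda^{t-1}|\Delta_1|/C$, and this suffices when $t>T_0$. Hence $\Delta_T$ is a nonzero vector of $\mathcal C(g^Tz)$. Let $\pi$ be the projection on $E^u(g^Tz)$ along $E^s(g^Tz)$. We have shown that
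\[\Phi:a\longmapsto\pi\big(y_T(a)-g^Tz\big)\]
is injective on the slice of $\mathcal A$. Its image is bounded.

Let $V_t$ be the derivative of $y_t$ along the slice at a point $a\in\mathcal A$. Then $V_1$ is $\eps$ times the inclusion, and $V_{t+1}=Df_a(y_t)V_t+\psi_w(y_t)V_1$. The same induction gives $V_{t+1}=(Df_a(y_t)+A''_t)V_t$ with $\|A''_t\|\le\min(C\lambda^{-t},\kappa/2)$, and shows that the image of $V_T$ lies in $\mathcal C(g^Tz)$. We now apply (H4) along the orbit of $gz(a)$. The sum of the errors $e_t$ is at most $CT\sqrt\eps+C\le C$. Since $z(a)\in B_T(z,3\rho)$, the Jacobian of $\Phi$ is at least $c\eps^uJ_T(z(a))\ge c\eps^uJ_T(z)$. The change of variables formula gives \eqref{eqBowen}.

\smallskip\noindent\emph{Step 2: summing over the orbits.} If the event of the lemma occurs, then $z(a)$ belongs to
\[Z=\{z\in\Lambda_g:\ |z-x|\le C_1\eps,\ g^nz\in S^{\delta/2}\}.\]
Let $\Sigma$ be a maximal $(T,\rho)$-separated subset of $Z$. By \eqref{eqBowen}, the probability of the event is at most $C\eps^{-u}\sum_{z\in\Sigma}1/J_T(z)$.

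Set $m=\lfloor n/2\rfloor$. Let $P$ be a maximal $(m,\rho/3)$-separated subset of $Z$, and $Q$ a maximal $(T-m,\rho/3)$-separated subset of $g^mZ$. To $z\in\Sigma$ we associate a pair $(p,q)\in P\times Q$ with $z\in B_m(p,\rho/3)$ and $g^mz\in B_{T-m}(q,\rho/3)$. This assignment is injective, so (H3) gives
\[\sum_{z\in\Sigma}\frac1{J_T(z)}\le C\sum_{p\in P}\frac1{J_m(p)}\ \sum_{q\in Q}\frac1{J_{T-m}(q)}.\]
The sets $B_{T-m}(q,\rho/6)$ are disjoint. By (H2), they are contained in $g^{-(n-m)}S^\delta$. So the second sum is at most $C\mu_g(S^\delta)$.

For the first sum, fix $p_0\in P$. For $p\in P$, let $p'$ be the intersection of the local stable manifold of $p$ with the local unstable manifold of $p_0$ (in the expanding case, $p'=p$). The point $p'$ is $C\eps$-close to $p_0$, and its forward orbit is $C\eps$-close to that of $p$. So the points $p'$ are $(m,\rho/4)$-separated. Take the unstable disc of small fixed radius around $g^mp'$, and pull it back to $p'$. The resulting discs are disjoint and have diameter at most $C\lambda^{-m}\le\eps$. By (H3) their volumes are at least $c/J_m(p)$. They all lie in one unstable disc of radius $C\eps$, so $\sum_p1/J_m(p)\le C\eps^u$.
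\end{proof}

\section{Equidistribution of orbits without repetition}

We keep the layer and the conditioning of section~\ref{secKick}. Fix $x_0\in E_N\cap U$ and a $1$-Lipschitz function $\varphi:\T^d\to[0,1]$. Set $x_t=F^t(x_0)$, and let $w_t$ be the window containing $x_t$. Let $\F_t$ be the $\sigma$-algebra generated by $x_0,\dots,x_t$ and the coefficients of $w_0,\dots,w_{t-1}$.

\begin{definition}
A time $t$ is \emph{fresh} if $t\ge L$, the point $x_t$ is in the core of $w_t$, and $w_t$ is neither sticky nor one of $w_0,\dots,w_{t-1}$.

A fresh time $t$ is an \emph{accident} if, for some $s\in[t+n,t+4n]$, the point $x_s$ is within $2\sqrt\delta$ of a sticky window or of a point $x_{s'}$ with $s'\in[0,t]\cup[t+n,s)$.
\end{definition}

Set $H=\lceil L^3\rceil$ and $\bar\varphi=\sup\{\mu_g(\varphi):g\in\U,\ \|g-g_0\|_{C^2}\le\sqrt\eps\}$.

\begin{lemma}\label{lemProba}
With probability at least $1-\exp(-cL^{7/4})$, there are at most $L^2$ accidents in $[0,\ell]$, and for every $s\le\ell$,
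\begin{equation}\label{eqAzuma}
\frac1H\sum_{\substack{s\le t<s+H\\ t\text{ fresh}}}\varphi(x_{t+n})\le C(\bar\varphi+L^{-1/10}).
\end{equation}
\end{lemma}

\begin{proof}[Proof of lemma \ref{lemProba}]
Suppose that $t$ is fresh. Conditionally on $\F_t$ and on all the other coefficients, $a_{w_t}$ is still uniform. So lemma~\ref{lemKick} applies to $x=x_t$. Together with lemma~\ref{lemSmall}, it gives for $t\le\ell$
\[\PP(t\text{ is an accident}\mid\F_t)\le C\ell^2\delta^c.\]
This event belongs to $\F_{t+4n}$. Hence the probability that $[0,\ell]$ contains $\lceil L\rceil$ accidents at mutual distances greater than $4n$ is at most $(C\ell^3\delta^c)^L\le\exp(-cL^{7/4})$. Otherwise there are at most $L(4n+1)\le L^2$ accidents.

Let $\chi_t=\varphi(x_{t+n})$ if $t$ is fresh, and $\chi_t=0$ if not. Applying lemma~\ref{lemKick} to the level sets of $\varphi$, we get $\E(\chi_t\mid\F_t)\le C(\bar\varphi+\delta)$. Since $\chi_t$ is $\F_{t+n}$-measurable, the variables $\chi_t-\E(\chi_t\mid\F_t)$ form a sequence of martingale differences when $t$ runs through a residue class modulo $n$. Each class has at least $cL^{11/5}$ elements in $[s,s+H)$. By Azuma's inequality, \eqref{eqAzuma} fails for a given $s$ with probability at most $n\exp(-cL^2)$.
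\end{proof}

Lemma~\ref{lemProba} says nothing about the periods during which the orbit only visits windows that it has already seen, and these periods may be long. We handle them by a deterministic argument. If it does not repeat itself, the orbit spends most of its time copying stretches of fresh times.

\begin{lemma}\label{lemComb}
Suppose that the conclusions of lemma~\ref{lemProba} hold. Let $\ell/3\le T\le\ell$, and suppose that $x_0,\dots,x_{T-1}$ are distinct and lie in cores. Then
\[\frac1T\sum_{t<T}\varphi(x_t)\le C(\bar\varphi+L^{-1/10}).\]
\end{lemma}

\begin{proof}[Proof of lemma \ref{lemComb}]
Call a time $s<T$ \emph{clean} if $x_s$ is at distance greater than $\sqrt\delta$ from the sticky windows and from $x_0,\dots,x_{s-1}$. A clean time $s\ge L$ is fresh.

\smallskip\noindent\emph{Step 1: runs of clean times.} Let $I\subset[0,T)$ be a maximal interval without accidents, and let $t\in I$ be fresh. We claim that every $s\in I\cap[t+3n,t+4n]$ is clean.

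Since $t$ is not an accident, the $n+1$ points $x_{t+n},\dots,x_{t+2n}$ are at distance greater than $2\sqrt\delta$ from each other, from $x_0,\dots,x_t$ and from the sticky windows. Each of the $n-1$ points $x_{t+1},\dots,x_{t+n-1}$ is within $\sqrt\delta$ of at most one of them. So some $t'\in[t+n,t+2n]$ is clean, hence fresh. We have $t'\in I$ and $s\in[t'+n,t'+4n]$. As $t'$ is not an accident, $x_s$ is far from $x_0,\dots,x_{t'}$ and from the sticky windows. As $t$ is not an accident, $x_s$ is far from $x_{t'},\dots,x_{s-1}$. This proves the claim.

By induction, the times of $I\cap[t+3in,t+4in]$ are clean for all $i\ge1$. So all the times of $I\cap[t+9n,\infty)$ are clean. When $t$ is the first fresh time of $I$, we call this interval a \emph{run}. There are at most $L^2+1$ runs. The points $x_s$, for $s$ in the runs, are at mutual distances greater than $\sqrt\delta$.

\smallskip\noindent\emph{Step 2: copying the runs.} Call a window \emph{exceptional} if it is sticky, or if it is first visited at a time $t<T$ outside the runs, or at an endpoint of a run. A first visit to a window that is not sticky is fresh unless it occurs before time $L$. So the number of exceptional windows is at most
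\[C+L+L^2+(9n+2)(L^2+1)\le L^3.\]
We \emph{mark} a time $s$ of a run if $x_s$ is within $\sqrt\delta/3$ of $w$ or of $f(w)$, for some exceptional window $w$. There are at most $2L^3$ marked times, and they include the endpoints of the runs.

For $t<T$, let $\sigma(t)$ be the time $s$ of a run such that $w_s=w_t$, if there is one. It exists when $w_t$ is not exceptional. Let $D(t)$ be the distance from $\sigma(t)$ to the set of marked times, with $D(t)=0$ if $\sigma(t)$ does not exist. We claim that
\begin{equation}\label{eqCopy}
D(t)\ge2\ \text{ and }\ 0\le t\pm1<T\quad\Longrightarrow\quad\sigma(t\pm1)=\sigma(t)\pm1.
\end{equation}
Let $s=\sigma(t)$. The times $s-1,s,s+1$ are unmarked and belong to the same run.

The point $x_{t+1}$ is $C\delta$-close to $x_{s+1}$, so $w_{t+1}$ is not exceptional. Then $x_{\sigma(t+1)}$ is $C\delta$-close to $x_{s+1}$, which forces $\sigma(t+1)=s+1$.

Likewise, $f(w_{t-1})$ is $C\delta$-close to $x_s$, so $w_{t-1}$ is not exceptional. Hence $\sigma(t-1)$ exists and $\sigma(t-1)+1$ belongs to a run. The point $x_{\sigma(t-1)+1}$ is $C\delta$-close to $x_s$, which forces $\sigma(t-1)+1=s$. This proves \eqref{eqCopy}. In particular, $|D(t+1)-D(t)|\le1$ for all $t$.

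\smallskip\noindent\emph{Step 3: counting.} Suppose that $D(t)\le H$ and $L'\le t<T-L'$. Then $D\le2H$ on $[t-L',t+L']$. During this interval, the orbit thus stays in a fixed family of at most $L^3+2L^3(4H+1)\le L^7$ windows. Since the points $x_t$ are distinct, lemma~\ref{lemItin} shows that the number of times with $D(t)\le H$ is at most
\[2L'+L^{CL/k}\le\exp(CL^{1/4}\log L)\le T/L.\]

Now suppose that $D(t)>H$ and $t<T-H$, and let $s=\sigma(t)$. The times $s,\dots,s+H-1$ are fresh, and by \eqref{eqCopy} we have $w_{t+j}=w_{s+j}$ for $j<H$. Hence \eqref{eqAzuma} gives
\[\frac1H\sum_{j<H}\varphi(x_{t+j})\le C\delta+\frac nH+\frac1H\sum_{j<H}\varphi(x_{s+j+n})\le C(\bar\varphi+L^{-1/10}).\]
It remains to average over $t$, using $H\le T/L$.
\end{proof}

\begin{proof}[Proof of theorem A]
Fix one of the functions $\varphi=\varphi_i$. There are at most $N^d$ starting points and $2^k$ layers, and the series $\sum_NN^d2^k\exp(-cL^{7/4})$ converges. So almost surely, for every large $N$, the conclusions of lemma~\ref{lemProba} hold for all starting points in $U$ and all layers of level $k$.

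Since $\ell<2^k/d$, property \eqref{eqLayer} shows that a segment of length at most $\ell$ lies in the cores of some layer. By (H5), $\bar\varphi\to\mu_f(\varphi)$ as $N\to\infty$, uniformly in the layer. So by lemma~\ref{lemComb}, the average of $\varphi$ is at most $C\mu_f(\varphi)+o(1)$ on every segment without repetition that starts in $U$ and has length in $[\ell/3,\ell]$. An orbit starting in $K$ enters $U$ after a bounded time. Cutting it into pieces, we get the same bound for all the segments considered in the theorem.

Almost surely this holds for all $i$, with the same constant $C$. Let $\nu$ be a limit of the uniform measures on such segments, along a sequence $N\to\infty$. Then $\nu(\varphi_i)\le C\mu_f(\varphi_i)$ for all $i$, so $\nu\le C\mu_f$. The segments are $C/N$-pseudo-orbits whose lengths go to infinity, so $\nu$ is $f$-invariant. Since $\mu_f$ is ergodic, $\nu=\mu_f$. The theorem follows by compactness of the space of probability measures.
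\end{proof}

\part{Discretizations of a prevalent expanding map}\label{partB}

From now on the maps of $\U$ are expanding, and $U=\T^d$. By theorem A the long cycles of $F$ equidistribute, so we have to show that the short ones attract few points.

\section{Short orbits}

Set $\ell'=\lceil\exp(L^{2/5})\rceil$, and let $Y$ be the set of points of $E_N$ whose forward orbit under $F$ has at most $\ell'$ elements.

\begin{lemma}\label{lemY}
$\E|Y|\le\exp(L^{19/25})$.
\end{lemma}

\begin{proof}[Proof of lemma \ref{lemY}]
We use once more the level $k=\lfloor L^{3/4}\rfloor$. By \eqref{eqLayer}, the orbit of a point of $Y$ lies in the cores of some layer. Fix this layer and condition as in section~\ref{secKick}. By lemma~\ref{lemItin}, at most $C^{L/k}$ points have an orbit that only visits sticky windows. For the other orbits $(x_t)$, there is a last time $t<\ell'$ at which a window $w$ that is not sticky is visited for the first time.

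Fix $x_0$ and $t$. Condition on $x_0,\dots,x_t$, with $x_t$ in the core of such a window $w$, and on all the coefficients except $a=a_w$. Write $f_a=g+\eps a\psi_w$. We bound the probability that after time $t$ the orbit stays in the union $V$ of the sticky windows and of the windows already visited. By lemma~\ref{lemItin}(a), the corresponding values of $a$ split into at most $(\ell'+C)^{CL/k}$ classes, within which the orbits are $\rho$-close on $[t,t+2L']$.

Let $a,a'$ be in the same class, with orbits $(x_s)$ and $(x'_s)$, and set $\alpha=\eps|a-a'|$. Both are $(\alpha+C/N)$-pseudo-orbits of $f_a$. By (H2), they are $C(\alpha+1/N)$-close on $[t+1,t+T_0+1]$. On this interval they are $C/N$-pseudo-orbits of $g$, because $w$ is not sticky. A second application of (H2) gives
\[\alpha-C/N\le|x_{t+1}-x'_{t+1}|\le C/N+C\lambda^{-T_0}\alpha,\]
with $C$ independent of $T_0$. As $T_0$ is large, $|a-a'|\le C/(\eps N)$. So each class has probability at most $C(\eps N)^{-d}$.

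Summing over the layer, $x_0$ and $t$, we get
\[\E|Y|\le2^k\Big(C^{L/k}+C\ell'(\ell'+C)^{CL/k}\eps^{-d}\Big)\le\exp(CL^{3/4}\log L).\qedhere\]
\end{proof}

\emph{In the rest of the paper we use the finer level $k=\lfloor L^{19/20}\rfloor$.} A point $x\in E_N$ is called \emph{isolated} if $|F^jx-x|>\delta^{1/4}$ for all $j\ge1$.

\begin{lemma}\label{lemIsol}
If the orbit of $x_0\in E_N$ falls into a cycle of length less than $\ell$, then either $x_0\in Y$, or this orbit contains an isolated point of $Y$.
\end{lemma}

\begin{proof}[Proof of lemma \ref{lemIsol}]
Let $\gamma$ be the cycle, and $\Gamma$ the set of points of $E_N$ whose forward orbit stays within $\delta^{1/8}$ of $\gamma$. This set is forward invariant, and $|\Gamma|\le\ell^{CL/k}<\ell'$ by lemma~\ref{lemItin}. So $\Gamma\subset Y$.

If $x_0\notin\Gamma$, let $x_t$ be the last point of its orbit outside $\Gamma$. Then $x_t\in Y$, and $x_t$ is at distance greater than $\delta^{1/8}$ from $\gamma$. Let $b_s$ be the largest distance to $\gamma$ of the points $x_{s'}$ with $s'\ge s$. This nonincreasing sequence goes from $b_t>\delta^{1/8}$ to $0$ in at most $\ell'$ steps. So for some $s\ge t$ we have $b_s-b_{s+1}>\delta^{1/8}/\ell'>\delta^{1/4}$. The point $x_s$ is then at distance $b_s$ from $\gamma$, hence isolated, and it belongs to $Y$.
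\end{proof}

\section{Trees of preimages}\label{secTree}

In this section we condition on $g=f-\xi_k$, and we use the parameters
\[R=\lfloor\exp(L^{4/5})\rfloor,\qquad j_0=\lfloor L^{17/20}\rfloor,\qquad j_1=\lfloor L^{9/10}\rfloor.\]
They satisfy $\log R=o(j_0)$, $j_0=o(j_1)$ and $j_1=o(k)$.

\subsection*{A branching process}
Let $x\in E_N$. The \emph{tree} of $x$ has vertices $v=(j,z)$, with $0\le j\le2R$ and $g^jz=x$. We write $|v|=j$, $z_v=z$ and $J(v)=J_j(z)$. The root is $(0,x)$, and the parent of $v$ is $v^-=(j-1,gz)$. By (H6), for every vertex $o$ and every $j$,
\begin{equation}\label{eqSum}
\sum_{v\text{ descendant of }o,\ |v|=|o|+j}\frac{J(o)}{J(v)}=\mathcal L^j1(z_o)\le C.
\end{equation}

Suppose that each vertex $v$ other than the root carries a function $\zeta_v:\T^d\to\R^d$ with $\|\zeta_v\|_{C^2}\le\sqrt\eps$. We define sets $X_v\subset E_N$ by $X_{\mathrm{root}}=\{x\}$ and
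\[X_v=\big\{p\in E_N\cap B(z_v,\rho):\ P_N\big(g(p)+\zeta_v(p)\big)\in X_{v^-}\big\}.\]
A point of $X_v$ starts a $C\sqrt\eps$-pseudo-orbit that reaches $x$ while staying $\rho$-close to the orbit of $z_v$. We extend both by the orbit of $x$, and (H2) gives $X_v\subset B(z_v,C\sqrt\eps)$. The difference of two such pseudo-orbits satisfies $\Delta_{t+1}=A_t\Delta_t+O(1/N)$, with $A_t$ close to $Dg(g^tz_v)$, and it vanishes at time $|v|$. By (H4), $|\Delta_0|\le C/N$. Hence
\begin{equation}\label{eqBounded}
|X_v|\le C.
\end{equation}

We consider two choices of the functions $\zeta_v$.
\begin{itemize}
\item In the \emph{true process}, $\zeta_v=\xi_k$ for all $v$. By induction on $j$, the set $F^{-j}(x)$ is the disjoint union of the sets $X_v$ with $|v|=j$.
\item In the \emph{model}, the $\zeta_v$ are independent copies of $\xi_k$. We then set $Z_j=Z_j(x)=\sum_{|v|=j}|X_v|$.
\end{itemize}

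\begin{lemma}\label{lemModel}
In the model, if $v$ is a descendant of $o$, then
\begin{equation}\label{eqMean}
\E\big(|X_v|\ \big|\ X_o\big)=\big(1+O(R\sqrt\eps)\big)\,|X_o|\,\frac{J(o)}{J(v)}.
\end{equation}
Moreover, for $j\le2R$,
\[\E Z_j=\mathcal L^j1(x)+O(R\sqrt\eps),\qquad\E Z_j^2\le CR,\qquad\PP(Z_R>0)\le C/R.\]
\end{lemma}

\begin{proof}[Proof of lemma \ref{lemModel}]
Choose a window $w$ of level $k$ whose core contains $z_v$. Then $\psi_w=1$ on $B(z_v,C\sqrt\eps)$. Condition on all the coefficients of $\zeta_v$ except $a=a_w$. On this ball, $g+\zeta_v=\tilde g+\eps a$, where $\tilde g$ is a fixed map with Jacobian $(1+O(\sqrt\eps))J_1(z_v)$.

Let $y\in X_{v^-}$. A point $p$ is sent to $y$ with probability at most $(2\eps N)^{-d}$. There is equality if $\tilde g(p)$ is in the cube of centre $y$ and side $2\eps-1/N$. The probability is zero if $\tilde g(p)$ is outside the cube of centre $y$ and side $2\eps+1/N$. The preimage near $z_v$ of either cube contains
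\[\Big(1+O(\sqrt\eps)+O\Big(\frac1{\eps N}\Big)\Big)\frac{(2\eps N)^d}{J_1(z_v)}\]
points of $E_N$. Hence
\begin{equation}\label{eqOneStep}
\E\big(|X_v|\ \big|\ X_{v^-}\big)=(1+O(\sqrt\eps))\,|X_{v^-}|/J_1(z_v).
\end{equation}
Iterating, we obtain \eqref{eqMean} and the value of $\E Z_j$.

Let $o$ be the last common ancestor of two vertices $v$ and $v'$. Given $X_o$, the sets $X_v$ and $X_{v'}$ are independent. By \eqref{eqBounded} and \eqref{eqMean},
\begin{equation}\label{eqTwo}
\E\big(|X_v|\,|X_{v'}|\big)\le C\frac{J(o)}{J(v)J(v')}.
\end{equation}
Summing with the help of \eqref{eqSum}, we get $\E Z_j^2\le C(j+1)$.

The last bound is a form of Kolmogorov's estimate for critical branching processes. Give the vertex $v$ the mass $M_v=h(z_v)|X_v|$. A nonzero mass lies in $[c,C]$. For the children $v$ of a vertex $o$, the numbers $h(z_v)/(J_1(z_v)h(z_o))$ are bounded from below and add up to $1$. There are at least two children, so \eqref{eqOneStep} gives $\E(M_v\mid X_o)\le(1-2c)M_o$. By Markov's inequality, $M_v\le(1-c)M_o$ with conditional probability at least $c$. Therefore there is a constant $T_1$ such that, given $X_o$, the total mass $W$ of the descendants of $o$ of depth $|o|+T_1$ is zero with probability at least $c$.

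Given $X_o\ne\emptyset$, the variable $W$ is bounded and has mean $(1+O(\sqrt\eps))M_o$. Its variance is at least $c$, since it vanishes with probability at least $c$. A Taylor expansion gives small constants $\theta_0,c_1>0$ such that, for $\eps^{1/4}\le\theta\le\theta_0$,
\[\E\big(e^{-\theta W}\mid X_o\big)\ge\exp\big(-(\theta-c_1\theta^2)M_o\big).\]
This also holds when $X_o=\emptyset$. Set $\theta_{i+1}=\theta_i-c_1\theta_i^2$, so that $c/i\le\theta_i\le C/i$ for $i\ge1$. Let $W_j=\sum_{|v|=j}M_v$ and $i=\lfloor R/T_1\rfloor$. The subtrees evolve independently, so
\[\E e^{-\theta_0W_{iT_1}}\ge\E e^{-\theta_1W_{(i-1)T_1}}\ge\dots\ge e^{-\theta_ih(x)}\ge1-C/R.\]
Since $W_{iT_1}\ge c$ when $Z_R>0$, the result follows.
\end{proof}

\subsection*{Comparison with the true process}
A vertex $v$ is \emph{examined} if it is not the root and $X_{v^-}\ne\emptyset$. The \emph{outcome} of a process is the list of its examined vertices $v$, together with the sets $X_v$. A \emph{conflict} is a pair of distinct examined vertices with $|z_v-z_{v'}|\le\sqrt\delta$.

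The occurrence of a given outcome is a conjunction of conditions, one for each examined vertex $v$. The condition at $v$ only involves the coefficients of the windows that meet $B(z_v,C\sqrt\eps)$. In the absence of conflict, these families of windows are disjoint. \emph{So an outcome without conflict has the same probability in the true process and in the model.} The total variation distance between the two laws is thus at most the probability of a conflict in the model. We will use two variants of this remark.
\begin{itemize}
\item We may condition the true process on the forward orbit $O$ of $x$. This only involves the windows that meet $O$. We then also count as a conflict any examined vertex within $\sqrt\delta$ of $O$.
\item We may compare the true processes of several roots with independent models. We then also count the conflicts between different trees.
\end{itemize}

\begin{lemma}\label{lemConflict}
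In the model, the following holds.
\begin{enumerate}[(a)]
\item If $O$ is a finite set at distance greater than $\sqrt\delta$ from all the $z_v$ with $1\le|v|<j_0$, then the probability that an examined vertex is within $\sqrt\delta$ of $O$ is at most $|O|R^{-100}$.
\item If $|g^jx-x|>\delta^{1/3}$ for $1\le j\le j_0$, then the probability of a conflict in the tree of $x$ is at most $R^{-100}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of lemma \ref{lemConflict}]
Let $B$ be a ball of radius $\delta^{1/4}$. As $j_1=o(k)$, the map $g^i$ is injective on $B$ for $i\le j_1$. Hence, for $i\le j_1$, $j\ge i$ and $y\in\T^d$,
\begin{equation}\label{eqSpread}
\sum_{z\in B,\ g^jz=y}\frac1{J_j(z)}\le C\lambda^{-i}\mathcal L^{j-i}1(y)\le C\lambda^{-i}.
\end{equation}
A vertex $v$ is examined with probability at most $C/J(v)$. So the probability in (a) is at most $CR|O|\lambda^{-j_0}$.

For (b), consider distinct vertices $v,v'$ with $|z_v-z_{v'}|\le\sqrt\delta$ and $|v|\ge|v'|$. Let $o$ be their last common ancestor, and set $i=|v|-|o|$ and $i'=|v'|-|o|$. By \eqref{eqTwo}, they are both examined with probability at most $CJ(o)/(J(v)J(v'))$.

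We first sum over the pairs with $i\ge j_0$. For fixed $o$, $v'$ and $i$, the sum over $v$ is at most $C\lambda^{-j_0}/J(v')$ by \eqref{eqSpread}. By \eqref{eqSum}, the total is at most $CR^3\lambda^{-j_0}$.

Now suppose that $i<j_0$, and set $p=i-i'$. We have $g^iz_v=z_o$ and $g^iz_{v'}=g^pz_o$. The local injectivity of $g^i$ shows that $p\ge1$. Moreover, for $0\le t\le j_1$,
\[|g^{t+p}z_o-g^tz_o|\le C^{j_0+j_1}\sqrt\delta\le\delta^{1/3}.\]
The hypothesis on $x$ then forces $|o|>j_1$. By (H1) and lemma~\ref{lemSmall}, $z_o$ is $C\delta^{1/3}$-close to one of at most $C^{j_0}$ periodic points. For fixed $o$, the sum over $v$ and $v'$ is at most $Cj_0^2/J(o)$. By \eqref{eqSpread}, the total is at most $RC^{j_0}\lambda^{-j_1}$.
\end{proof}

\begin{rem}\label{remInv}
Expansion is used in an essential way in lemma~\ref{lemY} and in \eqref{eqBounded}. For an invertible attractor, the preimages of a point spread along the stable direction while they remain in a single window. We have no useful bound on their number.
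\end{rem}

\section{Physical measures}

We first bound the basins of the short cycles.

\begin{prop}\label{propBasin}
With probability at least $1-R^{-1/2}$, at most $R^3$ points of $E_N$ fall into cycles of length less than $\ell$.
\end{prop}

\begin{proof}[Proof of proposition \ref{propBasin}]
Call $x\in E_N$ \emph{heavy} if more than $R^2$ points have an orbit that passes through $x$. Fix $x$, and condition on $g$ and on the forward orbit $O$ of $x$. Suppose that $x$ is isolated and belongs to $Y$. These two properties only depend on this orbit.

We check the hypotheses of lemma~\ref{lemConflict}. For $j\le j_0$, the maps $F^j$ and $g^j$ are $C^{j_0}\sqrt\eps$-close on $E_N$, so the hypothesis of (b) holds. If a vertex of depth $j\in[1,j_0)$ were within $\sqrt\delta$ of some $F^ix$, then $|x-F^{i+j}x|\le C^{j_0}\sqrt\delta$, and $x$ would not be isolated. So the hypothesis of (a) holds too.

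Since $|O|\le\ell'\le R$, the conditioned true process is within $2R^{-99}$ of the model in total variation. By lemma~\ref{lemModel}, the conditional probability that $x$ is heavy is at most
\[\PP(Z_R>0)+\PP\Big(\sum_{j<R}Z_j>R^2\Big)+2R^{-99}\le C/R.\]

Summing over $x$, we see that $Y$ contains a heavy isolated point with probability at most $C\,\E|Y|/R$. The probability that $|Y|>R/2$ satisfies the same bound. By lemma~\ref{lemY}, the sum of these two probabilities is at most $R^{-1/2}$. Outside these events, lemma~\ref{lemIsol} shows that at most $|Y|(1+R^2)\le R^3$ points fall into cycles of length less than $\ell$.
\end{proof}

For theorem C we must also rule out oscillations in time. Set $m_j=F^j_*\Leb_N$, so that $m_j(\{x\})=N^{-d}|F^{-j}(x)|$.

\begin{prop}\label{propSmooth}
With probability at least $1-R^{-c}$,
\begin{align}
\dist(m_j,g^j_*\Leb)&\le R^{-1}&&\text{for all }j\le2R,\label{eqEarly}\\
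\|m_{j+1}-m_j\|_{\ell^1(E_N)}&\le R^{-c}&&\text{for all }j\ge2R.\label{eqLate}
\end{align}
\end{prop}

\begin{proof}[Proof of proposition \ref{propSmooth}]
Condition on $g$. Take $Q=R^{10}$ independent uniform roots $x_1,\dots,x_Q\in E_N$, with independent models.

We first bound the probability of a conflict. By (H1) and lemma~\ref{lemSmall}, a root fails the hypothesis of lemma~\ref{lemConflict}(b) with probability at most $C^{j_0}\delta^{1/3}$. Now consider two roots $x,x'$, and let $O$ be the set of positions of the examined vertices of $x$. We have $\E|O|\le CR$. If $x'$ fails the hypothesis of lemma~\ref{lemConflict}(a), then it is within $\delta^{1/3}$ of $g^j(O)$ for some $j<j_0$. Given $O$, this has probability at most $Cj_0|O|\delta^{1/3}$. Altogether, a conflict has probability at most $R^{-50}$.

We can therefore couple the true processes with the models, keeping the same roots, so that they agree with probability at least $1-R^{-50}$. For $j\le2R$, write $Z^F_j(x)=|F^{-j}(x)|$. We have $\E Z_j^F(x_i)=1$ exactly. By lemma~\ref{lemModel} and (H6), $\E Z_j(x_i)=1+O(R\sqrt\eps)$. Using $|b|=b+2\max(-b,0)$ and the Cauchy--Schwarz inequality, we get
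\begin{equation}\label{eqL1}
\E\big|Z^F_j(x_i)-Z_j(x_i)\big|\le CR\sqrt\eps+2\big(R^{-50}\,\E Z_j(x_i)^2\big)^{1/2}\le R^{-20}.
\end{equation}

Let $\varphi$ be one of the functions defining $\dist$. The number $m_j(\varphi)$ is the conditional expectation of $\frac1Q\sum_i\varphi(x_i)Z^F_j(x_i)$ given $f$. The variables $\varphi(x_i)Z_j(x_i)$ are independent, with mean $(g^j_*\Leb)(\varphi)+O(R\sqrt\eps)$ and variance at most $CR$. By \eqref{eqL1} and Jensen's inequality,
\[\E\dist(m_j,g^j_*\Leb)\le2R^{-20}+C\sqrt{R/Q}\le R^{-4}.\]
Markov's inequality and a sum over $j\le2R$ give \eqref{eqEarly}.

For \eqref{eqLate}, let $s=\lfloor c\log R\rfloor$, with $c$ so small that a point has at most $R^{1/4}$ preimages under $g^{s+1}$. Set $j=R+s$, and condition the model of $x_1$ on the sets $X_o$ with $|o|=R$. Then $Z_{j+1}-Z_j$ is a sum of at most $Z_R$ independent terms, one for each nonempty $X_o$. By \eqref{eqBounded}, each term is bounded by $CR^{1/4}$. By \eqref{eqSum}, \eqref{eqMean} and (H6), its mean is
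\[|X_o|\big(\mathcal L^{s+1}1-\mathcal L^s1\big)(z_o)+O(R\sqrt\eps)=O(\lambda^{-s}).\]
Lemma~\ref{lemModel} gives $\E\sqrt{Z_R}\le(\E Z_R\,\PP(Z_R>0))^{1/2}\le CR^{-1/2}$. Hence, by \eqref{eqL1},
\begin{align*}
\E\|m_{j+1}-m_j\|_{\ell^1}&=\E\big|Z^F_{j+1}(x_1)-Z^F_j(x_1)\big|\\
&\le2R^{-20}+C\lambda^{-s}\,\E Z_R+CR^{1/4}\,\E\sqrt{Z_R}\le R^{-3c}
\end{align*}
for some $c>0$. Markov's inequality gives the bound of \eqref{eqLate} for this value of $j$. The push-forward by $F$ does not increase the $\ell^1$ norm, so the bound persists at all later times.
\end{proof}

\begin{proof}[Proof of theorems B and C]
Let $\NN_1$ be the set of $N$ for which the conclusions of propositions \ref{propBasin} and \ref{propSmooth} hold. For large $N$ we have $\PP(N\notin\NN_1)\le e^{-\sqrt{\log N}}$. So almost surely $\NN_0\setminus\NN_1$ is finite. Almost surely, we also have $\sum_{N\notin\NN_1}1/N<\infty$, since this sum has finite expectation. Hence $\NN=\NN_0\cup\NN_1$ has density one, and its large elements belong to $\NN_1$. We may assume that the conclusion of theorem A holds as well.

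Let $N\in\NN$ be large, and let $G_N$ be the set of points that fall into cycles of length at least $\ell$. Its complement has at most $R^3\le\exp(L^{5/6})$ points. By theorem A applied to these cycles, $\mu^f_{N,x}\to\mu_f$ uniformly for $x\in G_N$. Since $\Leb_N(G_N)\to1$, we get $\mu_N^f\to\mu_f$. This proves theorem B.

As $N\to\infty$, the map $g=f-\xi_k$ tends to $f$ in the $C^2$ topology. By (H5) and (H6), $\sup_j\dist(g^j_*\Leb,f^j_*\Leb)\to0$. So \eqref{eqEarly} proves theorem C for the times $j\le2R$.

For $j\ge2R$, estimate \eqref{eqLate} shows that $m_j$ is within $\ell R^{-c}=o(1)$ of
\[\frac1\ell\sum_{i<\ell}m_{j+i}=\int\Big(\frac1\ell\sum_{i<\ell}\delta_{F^{j+i}(x)}\Big)\,d\Leb_N(x).\]
If $x\in G_N$, any $\ell$ consecutive points of its orbit are distinct. By theorem A, the integrand tends to $\mu_f$ uniformly in $x\in G_N$ and in $j$. Hence $m_j\to\mu_f$ uniformly in $j\ge2R$. By (H6) the same is true of $f^j_*\Leb$, and theorem C follows.
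\end{proof}

\end{document}
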